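# Soliton resolution and generic splitting of double pulses in the fifth-order KdV equation

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine the long-time behavior of all finite-energy solutions of the fifth-order Korteweg–de Vries equation which start near two well-separated solitary waves with oscillatory tails and nearly equal speeds. This region of phase space contains infinitely many double pulses, half of which are stable in the standard particle approximation. For all but finitely many wavespeeds, we prove that every solution either converges to a double pulse or splits into two solitary waves. For an open and dense set of initial data, it splits into two waves with different speeds. The main step is a rigidity theorem: a solution in this region which does not radiate is a traveling wave. In particular, there are no oscillating bound states and no elastic collisions. We also prove the required spectral properties of the single pulse, and its asymptotic stability.

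## 1. Introduction

Many dispersive equations support solitary waves whose tails oscillate as they decay. The oscillations allow two such waves to lock together at certain distances and travel as a double pulse. These bound states were predicted by Gorshkov and Ostrovsky [10], and were later constructed by dynamical and variational methods [4, 5, 24]. In dissipative systems, their stability is decided by finitely many small eigenvalues [25]. In Hamiltonian systems of KdV type, these eigenvalues meet the essential spectrum, and the pulses can exchange energy with radiation.

The standard example is the fifth-order KdV, or Kawahara, equation
$$u_t=\partial_x(u_{xxxx}-u_{xx}-u^2).\tag{1.1}$$
Its solitary wave of speed $c$ has oscillatory tails when $c>1/4$. To leading order, the distance $\ell$ between two such waves obeys Newton's law
$$M\ddot\ell=-2V'(\ell),\tag{1.2}$$
where $M>0$ and $V$ is a damped sinusoid. Double pulses correspond to the critical points of $V$. According to (1.2), those at the minima are stable and are surrounded by oscillating bound states, and simulations support this picture [6, 8, 20]. Chugunova and Pelinovsky [8] argued that the associated embedded eigenvalues persist on the imaginary axis. Parker and Sandstede [20] regard stability as an open question. They found instability bubbles on periodic domains, and suggested that the spectrum on the line may nevertheless be imaginary.

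We answer the underlying nonlinear question. For all but finitely many $c>1/4$, we prove the following about solutions which start near two well-separated pulses of speed $c$.

- The solution consists of two well-separated pulses and a small remainder for all time.
- It either converges to a double pulse or splits into two single pulses.
- For an open and dense set of data, it splits and the final speeds differ.

The oscillating bound states of (1.2) are therefore transient, and a generic perturbation of any well-separated double pulse breaks it apart permanently. At these speeds and separations, the spectral stability asserted in [8] does not hold either (Lemma 9.1).

The closest nonlinear results concern waves with monotone tails. The interaction of two nearly equal solitons was described in [16, 18] for generalized KdV equations and in [22] for the Zakharov–Kuznetsov equation; see also [11]. There the force between the solitons has one sign, so there are no potential wells. For (1.1), uniqueness and the spectral properties of the single pulse are understood when $c\le1/4$ [1, 2, 3]. Its asymptotic stability is known for small speeds and near one explicit solution [12].

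We use the weighted spaces of Pego and Weinstein [21], together with the strategy of Martel and Merle [15], which reduces convergence to a rigidity theorem. The new difficulty is that rigidity is false for (1.2). It has to come from an effect which the particle approximation does not see. We detect this effect through the conservation of $\int u$, which has been used to exclude pure solitons in other settings [19].

Section 2 introduces the primary pulse and explains the mechanism. Section 3 contains the setup, and Section 4 states the main results. These are proved in Sections 5–9, and Section 10 lists some remaining questions.

## 2. Background and motivation

Let $\mathcal D=\partial_x^4-\partial_x^2$, and let $\langle\cdot,\cdot\rangle$ be the inner product of $L^2(\mathbb R)$. Equation (1.1) is globally well-posed in $H^s$, $s\ge0$, by a contraction argument [7, 9]. Its flow maps $\Phi_t$ are thus smooth diffeomorphisms of $H^2$, and the energy identities below are justified by approximation with smooth solutions. The equation is invariant under the reflection $(t,x)\mapsto(-t,-x)$ and conserves
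$$\mathcal P(u)=\frac12\int u^2,\qquad \mathcal E(u)=\int\Big(\frac12u_{xx}^2+\frac12u_x^2-\frac13u^3\Big).$$
Smooth, exponentially localized solutions also satisfy
$$\frac d{dt}\int u=0,\qquad \frac d{dt}\int xu=2\mathcal P(u).\tag{2.1}$$

The profile of a traveling wave $q(x-ct)$ solves
$$\mathcal Dq+cq-q^2=0.\tag{2.2}$$
For $c=36/169$ there is the explicit solution $\frac{105}{338}\operatorname{sech}^4\big(x/(2\sqrt{13})\big)$. The primary pulse is computed in [20] by continuation from it, and its nondegeneracy and slope condition are taken there as hypotheses (see also [8, Section 2]). We prove them.

**Theorem 2.1.** *The explicit solution extends to an analytic curve $c\mapsto q_c\in H^2$, $c\ge36/169$, of even solutions to (2.2). The operator $\mathcal L_c=\mathcal D+c-2q_c$ has exactly one negative eigenvalue, which is simple, and its kernel is spanned by $q_c'$. Moreover, $\frac d{dc}\mathcal P(q_c)>0$.*

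We write
$$\psi_c=\partial_cq_c,\qquad P(c)=\mathcal P(q_c),\qquad M=P',\qquad I(c)=\int q_c .$$
By the standard argument of [27], Theorem 2.1 implies that $\mathcal L_c$ is $H^2$-coercive on $\{q_c,q_c'\}^\perp$. Integrating (2.2) gives
$$cI=2P,\qquad I+cI'=2M.\tag{2.3}$$

For $c>1/4$, let $\mu(c)=\alpha+i\beta$ be the root of $\mu^4-\mu^2+c=0$ in the first quadrant, so that $4\alpha^2=2\sqrt c+1$ and $4\beta^2=2\sqrt c-1$. Define
$$V_c(\ell)=\int q_c(x+\ell)q_c(x)^2dx,\qquad G_c(\ell)=\int q_c(x+\ell)q_c(x)\,dx .$$

**Lemma 2.2.** *Locally uniformly in $c>1/4$, the pulse $q_c$ and its $x$-derivatives are $O(e^{-\alpha|x|})$. There is a continuous function $\Gamma(c)\ne0$ such that, as $\ell\to\infty$,*
$$V_c=\operatorname{Re}(\Gamma e^{-\mu\ell})+O(e^{-3\alpha\ell/2}),\qquad G_c=\ell\operatorname{Re}(\mu'\Gamma e^{-\mu\ell})+O(e^{-\alpha\ell}).$$
*These expansions may be differentiated in $\ell$.*

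*Proof.* The Green's function of $\mathcal D+c$ is $2\operatorname{Re}(\mu'e^{-\mu|x|})$. By the stable manifold theorem and (2.2),
$$q_c(x)=\operatorname{Re}(Ke^{-\mu x})+O(e^{-3\alpha x/2})\quad(x\ge0),\qquad K=2\mu'\int e^{\mu x}q_c^2,$$
and likewise for derivatives. All spatial eigenvalues have real part $\pm\alpha$, so no nonzero solution is $O(e^{-3\alpha x/2})$. Hence $K\ne0$. Substitution gives the formula for $V_c$ with $\Gamma=K^2/(2\mu')$. In $G_c$, the nonoscillating part of the product on $-\ell<x<0$ contributes $\frac\ell2\operatorname{Re}(K^2e^{-\mu\ell})$, and the rest is $O(e^{-\alpha\ell})$. ∎

It follows that
$$W(\ell):=IG_c(\ell)+I'\ell V_c'(\ell)=\ell\operatorname{Re}(\Theta\Gamma e^{-\mu\ell})+O(e^{-\alpha\ell}),\qquad\Theta=I\mu'-I'\mu.\tag{2.4}$$
We will see that, at fixed momentum, a localized pair of pulses has $\int u\approx\text{const}+W(\ell)/(cM)$. The factor $\ell$ makes $W$ larger than the kinetic and potential energies in (1.2). Since $\int u$ is conserved, the distance should not be able to change unless the pair radiates. Section 7 turns this observation into an exact statement.

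## 3. Mathematical setup

### 3.1. The wavespeed

We fix $c_0>1/4$ with the following properties.

**Hypothesis 3.1.**

(i) The operator $\partial_x\mathcal L_{c_0}$ on $L^2$ has no nonzero imaginary eigenvalue.

(ii) $\operatorname{Im}\Theta=I\beta'-I'\beta$ does not vanish at $c_0$.

**Theorem 3.2.** *Hypothesis 3.1 holds for all but finitely many $c_0>1/4$.*

### 3.2. Two-pulse states

Let $\mathcal U(\eta)\subset H^2$ be the open set of functions
$$q_{c_0}(\cdot-y_1)+q_{c_0}(\cdot-y_2)+f,\qquad y_2-y_1>1/\eta,\quad\|f\|_{H^2}<\eta.$$
For small $\eta$, the implicit function theorem gives each $u\in\mathcal U(\eta)$ a unique decomposition
$$u=q_1+q_2+\varepsilon,\qquad q_j=q_{c_j}(\cdot-x_j),\qquad\langle\varepsilon,q_j\rangle=\langle\varepsilon,q_j'\rangle=0,\tag{3.1}$$
with $\|\varepsilon\|_{H^2}+|c_j-c_0|+|x_j-y_j|\le C\eta$. The parameters are $C^1$ along solutions. By uniqueness, they are continuous on $\mathcal U(\eta)$ with respect to convergence in $L^2_{\rm loc}$. We write
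$$\psi_j=\psi_{c_j}(\cdot-x_j),\qquad\ell=x_2-x_1,\qquad v=c_2-c_1.$$
A *double pulse* is a solution of (2.2) in such a set. Every $\mathcal U(\eta)$ contains infinitely many of them [8, 24].

## 4. Dynamics of two-pulse states

In this section we assume Hypothesis 3.1. The first theorem classifies all solutions, with no decay, symmetry, or ordering of speeds assumed for the data.

**Theorem 4.1 (Soliton resolution).** *For every sufficiently small $\eta>0$ there is $\delta>0$ with the following property. If $u(0)\in\mathcal U(\delta)$, then $u(t)\in\mathcal U(\eta)$ for all $t\in\mathbb R$, and exactly one of the following holds as $t\to\infty$.*

*(a) Splitting: $\ell(t)\to\infty$, $\dot x_j(t)\to c_j^+$ with $c_1^+\le c_2^+$, and*
$$\big\|u(t)-q_{c_1^+}(\cdot-x_1(t))-q_{c_2^+}(\cdot-x_2(t))\big\|_{H^1(x>c_0t/2)}\to0.$$

*(b) Capture: there is a double pulse $Q\in\mathcal U(2\eta)$, of speed $c^+$, such that $\dot x_1(t)\to c^+$ and*
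$$\|u(t)-Q(\cdot-x_1(t))\|_{H^1(x>c_0t/2)}\to0.$$

We say that a solution *splits strictly* if $\ell\to\infty$ and the $c_j(t)$ converge to limits $c_1^+<c_2^+$.

**Theorem 4.2 (Generic splitting).** *The data whose solutions split strictly form an open and dense subset of $\mathcal U(\delta)$. In particular, every double pulse in $\mathcal U(\delta)$ is orbitally unstable.*

Both results rest on the next one.

**Theorem 4.3 (Rigidity).** *Let $u(0)\in\mathcal U(\delta)$, and suppose that*
$$\lim_{A\to\infty}\ \sup_{t\in\mathbb R}\int_{x\notin[x_1(t)-A,\,x_2(t)+A]}u(t,x)^2dx=0.$$
*Then $u$ is a traveling wave.*

Thus $\mathcal U(\delta)$ contains no solution which is periodic or quasiperiodic modulo translations, apart from the double pulses. It contains no orbit connecting two double pulses. It also contains no elastic collision, that is, no solution which approaches a sum of two separating pulses in $L^2(\mathbb R)$ in both time directions.

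The same estimates apply to one pulse.

**Theorem 4.4.** *If $\|u(0)-q_{c_0}\|_{H^2}$ is small, then $u(t)$ stays close in $H^2$ to the translates of $q_{c_0}$. There are $c^+$ and $x_1(t)$ such that $\|u(t)-q_{c^+}(\cdot-x_1(t))\|_{H^1(x>c_0t/2)}\to0$.*

In the proofs, $C$ and $\kappa$ denote large and small positive constants, and $A\simeq B$ means $\kappa B\le A\le CB$.

## 5. Proof of Theorems 2.1 and 3.2

Put $q_c(x)=c\,\phi(c^{1/4}x)$ and $b=c^{-1/2}$. Then (2.2) becomes
$$m\phi=\phi^2,\qquad m=\partial_x^4-b\partial_x^2+1.\tag{5.1}$$
Let $L=m-2\phi$. We work on the compact interval $0\le b\le13/6$. The explicit solution is $\phi=\frac{35}{24}\operatorname{sech}^4(x/\sqrt{24})$, at $b=13/6$.

### 5.1. Proof of Theorem 2.1

For a nonzero $H^2$ solution of (5.1), let $T=\int\phi^3$, $N=\int\phi^2$ and $D=\int\phi'^2$. Testing the equation with $\phi$ and $x\phi'$ gives
$$\int\phi''^2=\frac T{12}-\frac{bD}2,\qquad N=\frac{11T}{12}-\frac{bD}2.\tag{5.2}$$
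Hence $bD\le T/6$ and $N/T\in[\frac56,\frac{11}{12}]$. The sharp Gagliardo–Nirenberg inequality [26] gives
$$T^4<\tfrac{36}{125}N^5D.\tag{5.3}$$
It is strict because its optimizers are $\operatorname{sech}^2$ profiles, which do not solve (5.1).

*Step 1: a comparison function.* Define $z=z(b)>0$ by $5bz+\frac{275}7z^2=1$, so that $0.07<z<0.16$. Set
$$g=1+bz+\tfrac{25}7z^2=\tfrac65\big(1-\tfrac{25}7z^2\big),\qquad\bar T=\frac{5\sqrt5}6\frac{g^3}{\sqrt z},\qquad\bar N=\frac{\bar T}g,\qquad\bar D=z\bar N.$$
These quantities satisfy the second identity in (5.2), and they satisfy (5.3) with equality. Also, $\bar N/\bar T\in[\frac56,\frac{11}{12}]$ and $d\bar T/db=3\bar D$.

Suppose that $T\le\bar T$. With $\theta=N/T$ and $\bar\theta=\bar N/\bar T$,
$$\theta^5\big(\tfrac{11}{12}-\theta\big)=\frac{bN^5D}{2T^6}\ge\frac{125\,b}{72\,\bar T^2}=\bar\theta^5\big(\tfrac{11}{12}-\bar\theta\big).$$
The function on the left decreases on $[\frac56,\frac{11}{12}]$, so $\theta\le\bar\theta$. Together with (5.3), this shows that
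$$T\le\bar T\ \Rightarrow\ N\le\bar N,\qquad\qquad T=\bar T\ \Rightarrow\ D>\bar D.\tag{5.4}$$

*Step 2: a spectral gap.* Assume $T\le\bar T$. Write $L=m^{1/2}(1-2B)m^{1/2}$, where $B=m^{-1/2}\phi\,m^{-1/2}$ is the Birman–Schwinger operator. It has the eigenvalues $1$ and $\frac12$, with eigenfunctions $m^{1/2}\phi$ and $m^{1/2}\phi'$.

The Green's function $g_b$ of $m$ satisfies $\|g_b\|_{L^2}^2=\frac{b+3}{4(b+2)^{3/2}}$. Let $n=5z(b+2)=1+10z-\frac{275}7z^2$. By Young's inequality and (5.4),
$$\operatorname{tr}B^2=\iint\phi(x)g_b(x-y)^2\phi(y)\,dx\,dy\le\bar N\|g_b\|_{L^2}^2=\frac32\big(1-\tfrac{25}7z^2\big)^2\,\frac{n+5z}{n^{3/2}}.$$
Since $\frac{25}7z^2\le\frac1{11}$, we have $(1-\frac{25}7z^2)^2\le1-\frac{75}{11}z^2$. By convexity, $n^{3/2}\ge\sqrt{8/5}\,(\frac32n-\frac45)$. The polynomial
$$\tfrac54\big(\tfrac32n-\tfrac45\big)-\big(1-\tfrac{75}{11}z^2\big)(n+5z)=-\tfrac18+\tfrac{15}4z-\tfrac{2425}{88}z^2+\tfrac{1125}{11}z^3-\tfrac{1875}7z^4$$
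is concave, because its second derivative has negative discriminant. It exceeds $0.01$ at $z=0.07$ and at $z=0.16$, so it is positive between them. Therefore
$$\operatorname{tr}B^2\le\tfrac{15}8\sqrt{5/8}<1+\tfrac14+0.482^2.$$
On the orthogonal complement of the two known eigenfunctions, we conclude that
$$1-2B\ge0.036.\tag{5.5}$$
Thus $L$ has one negative direction and kernel $\mathbb R\phi'$. If $\phi$ is even, $L^{-1}$ is bounded on even functions, uniformly in $b$.

*Step 3: continuation.* At $b=13/6$,
$$T=\big(\tfrac{35}{24}\big)^3\tfrac{512}{693}\sqrt{24}<11.23<11.25<\bar T.$$
The implicit function theorem continues the even solution analytically towards smaller $b$ as long as $T\le\bar T$. Since $\partial_b\phi=L^{-1}\phi''$ is bounded in $H^2$, the branch has a limit at the end of any such interval. The limit is nonzero because $N\le T\le\|\phi\|_\infty N$.

The action of $\phi$ equals $T/6$, and its $b$-derivative is $D/2$. Hence $dT/db=3D$. At the largest $b$ with $T=\bar T$, (5.4) would give $\frac d{db}(T-\bar T)>0$, although $T<\bar T$ to the right of this point. The branch therefore continues analytically through $b=0$, with $T<\bar T$ on $[0,13/6]$.

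*Step 4: the slope.* Let $\zeta=\phi+\frac14x\phi'$ and $f=\frac b2\phi''$. Then $\phi=-L\zeta+f$, and so
$$-\langle L^{-1}\phi,\phi\rangle=\langle\zeta,\phi+f\rangle-\langle L^{-1}f,f\rangle=\tfrac{77}{96}T-bD-\langle L^{-1}f,f\rangle.$$
The symbol of $m$ is at least $(b+2)\xi^2$, so $\langle m^{-1}f,f\rangle\le\frac{b^2D}{4(b+2)}\le0.13\,bD$. By (5.5), $\langle L^{-1}f,f\rangle\le3.62\,bD$. Since $bD\le T/6$ and $\frac{77}{96}>\frac{4.62}6$, we obtain $\langle L^{-1}\phi,\phi\rangle<0$. This is equivalent to $M>0$. ∎

### 5.2. Exponentially weighted spaces

For $a>0$, let $X^s=\{f:e^{ax}f\in H^s\}$. For $0<a\le1/10$ and $\nu=i\xi-a$,
$$\operatorname{Re}(\nu^5-b\nu^3+\nu)=-a\big[5\xi^4+(3b-10a^2)\xi^2+1-ba^2+a^4\big]\le-\tfrac a2(1+\xi^4).\tag{5.6}$$
By (5.6) and symmetry, for imaginary $\lambda$ the equation $\nu^5-b\nu^3+\nu=\lambda$ has no root with $0<|\operatorname{Re}\nu|\le1/10$. For the linearization about any solitary wave, an $L^2$ eigenfunction with imaginary eigenvalue is therefore $O(e^{-|x|/10})$.

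**Lemma 5.1.** *In the half-plane $\operatorname{Re}\lambda\ge-a/4$, the spectrum of $\partial_xL$ on $X^0$ consists of finitely many eigenvalues of finite multiplicity, and the resolvent is bounded for large $|\lambda|$, uniformly in $b$. No eigenvalue has positive real part. The imaginary eigenvalues are the same as on $L^2$, and $0$ has algebraic multiplicity two.*

*Proof.* By (5.6), the operator $\partial_x\phi\,(\lambda-\partial_xm)^{-1}$ is compact in this half-plane, and its norm tends to zero as $|\lambda|\to\infty$. This gives the first statement.

Let $f\in X^5$ be an eigenfunction with $\operatorname{Re}\lambda\ge0$. By (5.6), no spatial root has $-a\le\operatorname{Re}\nu<0$. If $\operatorname{Re}\lambda>0$, none is imaginary either, so $f$ is exponentially localized. Then $\langle f,\phi\rangle=\langle Lf,f\rangle=0$. Coercivity forces $f\in\mathbb C\phi'$, a contradiction.

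If $\lambda=i\tau$, there is exactly one imaginary root $i\xi$, and it is simple. Thus $f=Ae^{i\xi x}$ plus an exponentially small term as $x\to-\infty$. Integrate the identity $\frac12(|Lf|^2)'=-\tau\operatorname{Im}(f\overline{Lf})$ over $(y,\infty)$ and let $y\to-\infty$. The boundary terms give
$$(\xi^4+b\xi^2+1)(5\xi^4+3b\xi^2+1)|A|^2=0,$$
so $f\in L^2$.

Finally, the kernel is spanned by $\phi'$, and $L^{-1}\phi$ is a generalized eigenfunction. The chain stops there because $\langle L^{-1}\phi,\phi\rangle\ne0$. ∎

### 5.3. Proof of Theorem 3.2

Let $\mathcal Z$ be the set of $b\in[0,13/6]$ for which there is a nonzero imaginary eigenvalue. By Lemma 5.1, such eigenvalues are bounded and stay away from $0$. Hence $\mathcal Z$ is closed.

We first show that $13/6\notin\mathcal Z$, using Martel's dual virial argument [14]. In the variable $y=x/\sqrt{24}$, with $s=\operatorname{sech}^2y$, the operator $L$ is a multiple of $\tilde L=\partial_y^4-52\partial_y^2+576-1680s^2$. For localized $w$, put $h=\sqrt s\,(w'+4w\tanh y)$. Integration by parts gives
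$$\begin{aligned}-2\operatorname{Re}\int\tanh y\;\bar w\,\tilde Lw'&=\int5s|w''|^2+(136s+30s^2)|w'|^2+(384s+6912s^2-8280s^3)|w|^2\\&=\int5|h'|^2+(21+200s)|h|^2.\end{aligned}$$
If $\partial_y\tilde Lf=i\tau f$ with real $\tau\ne0$, then $w=\tilde Lf$ solves $\tilde Lw'=i\tau w$, and the left side vanishes. Hence $h=0$ and $w\in\mathbb C\phi$. Then $\tilde Lw'=0$, so $w=0$ and $f=0$.

Suppose that $\mathcal Z$ is infinite, and let $b_0<13/6$ be its largest accumulation point. By analytic perturbation theory in $X^0$, there are an integer $n$, a sign, and an eigenvalue $\lambda(\tau)$ at $b=b_0\pm\tau^n$ with these properties: $\lambda$ is analytic near $\tau=0$, $\lambda(0)\ne0$, and $\lambda$ is imaginary along a sequence $\tau\downarrow0$. All Taylor coefficients of $\lambda$ are then imaginary.

If the sign is $+$, an interval to the right of $b_0$ lies in $\mathcal Z$. If the sign is $-$, then for small $\tau>0$ the numbers $\lambda(\tau e^{\pm i\pi/n})$ are eigenvalues at $b_0+\tau^n$ with opposite real parts. Both are imaginary by Lemma 5.1, and again such an interval lies in $\mathcal Z$. This contradicts the choice of $b_0$, so $\mathcal Z$ is finite.

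For (ii), the function $c(\beta'/\beta-I'/I)$ is analytic on $(1/4,\infty)$ and tends to $+\infty$ as $c\downarrow1/4$. Since $I=c^{3/4}N(b)$, it tends to $-\frac12$ as $c\to\infty$. It therefore has finitely many zeros. ∎

## 6. Proof of stability of the two-pulse structure

We return to the original variables and assume Hypothesis 3.1 from now on. In this section we prove the first assertion of Theorem 4.1.

### 6.1. Preliminaries

Let $\mathcal A=\partial_x\mathcal L_{c_0}$. For small $a>0$, let $\Pi$ be its spectral projection in $X^0$ onto $\operatorname{span}\{q_{c_0}',\psi_{c_0}\}$.

**Lemma 6.1.** *There is a quadratic form $\Lambda(f)\simeq\|(1-\Pi)f\|_{X^0}^2$ with the following property. If $f\in L^2_{\rm loc}X^2$, $g\in L^2_{\rm loc}X^{-2}$ and $f_t-\mathcal Af-g\in\operatorname{ran}\Pi$, then*
$$\frac d{dt}\Lambda(f)\le-\kappa\Lambda(f)+C\|g\|_{X^{-2}}^2.$$
*Moreover, $\|f\|_{X^0}^2\le C\big(\Lambda(f)+\langle f,q_{c_0}\rangle^2+\langle f,q_{c_0}'\rangle^2\big)$.*

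*Proof.* By Lemma 5.1, the resolvent of $\mathcal A$ on $\ker\Pi$ is bounded in $\operatorname{Re}\lambda\ge0$. The Gearhart–Prüss theorem [23] then shows that $e^{t\mathcal A}$ decays exponentially on $\ker\Pi$. The projection $\Pi$ is bounded on each $X^s$ by elliptic regularity. By (5.6),
$$\langle\mathcal Af,f\rangle_{X^s}\le-\kappa\|f\|_{X^{s+2}}^2+C\|f\|_{X^s}^2,\qquad s=0,-2.$$
The case $s=-2$ and the decay give $\int_0^\infty\|e^{t\mathcal A}g\|_{X^0}^2dt\le C\|g\|_{X^{-2}}^2$ on $\ker\Pi$. With $h=(1-\Pi)f$, take
$$\Lambda(f)=\|h\|_{X^0}^2+C_1\int_0^\infty\|e^{t\mathcal A}h\|_{X^0}^2dt.$$
For large $C_1$, its derivative is at most $-\kappa\|h\|_{X^2}^2+C\|h\|_{X^2}\|g\|_{X^{-2}}$. The last statement holds because pairing with $q_{c_0}$ and $q_{c_0}'$ is injective on $\operatorname{ran}\Pi$. ∎

Let $\alpha_0=\alpha(c_0)$, fix a small $\gamma\in(0,\alpha_0/100]$, and put $\chi(x)=(1+e^{-\gamma x})^{-1}$. For a solution in $\mathcal U(\eta)$, define
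$$\mathcal N=\int\chi(x-x_1)\varepsilon^2,\qquad\nu_j^2=\int e^{-\alpha_0|x-x_j|/2}\varepsilon^2,\qquad r^2=\sum_j\int e^{-\gamma|x-x_j|}\varepsilon^2+e^{-1.9\alpha_0\ell}.$$
We also use a sharp and a rough measure of the interaction,
$$F=e^{-\ell\min_j\alpha(c_j)},\qquad\iota=e^{-0.99\alpha_0\ell}.$$
For $c$ near $c_0$, the pulse $q_c$ and its derivatives in $x$ and $c$ are $O(e^{-0.995\alpha_0|x|})$. All overlap integrals between the two pulses are therefore $O(\iota)$.

The remainder solves
$$\varepsilon_t=\partial_x\big(\mathcal D\varepsilon-2(q_1+q_2)\varepsilon-\varepsilon^2-2q_1q_2\big)+\sum_j\big[(\dot x_j-c_j)q_j'-\dot c_j\psi_j\big].\tag{6.1}$$
Differentiating the orthogonality conditions in (3.1) gives
$$|\dot x_j-c_j|+|\dot c_j|\le C(\nu_j+\iota)\le Cr.\tag{6.2}$$
In the derivative of $\langle\varepsilon,q_j\rangle$, the leading linear term cancels because $\mathcal L_cq_c'=0$. Hence
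$$M(c_j)\dot c_j=2\int q_1q_2q_j'+O(r^2),\qquad|\dot c_j|\le C(F+r^2).\tag{6.3}$$

If $u(0)\in\mathcal U(\delta)$, then, as long as $u(t)\in\mathcal U(\eta)$,
$$\|\varepsilon\|_{H^2}^2+\sum_j|c_j-c_0|^2\le C(\delta+v^2+\iota).\tag{6.4}$$
To see this, expand $\mathcal E+c_0\mathcal P$ about $q_1+q_2$. The linear term is $-2\langle q_1q_2,\varepsilon\rangle$ by (3.1). The quadratic term is coercive, by coercivity of $\mathcal L_{c_0}$ and a partition of unity on the scale $\ell$, as in [17]. Thus $\|\varepsilon\|_{H^2}^2\le C(\delta+\iota+\sum|c_j-c_0|^2)$. Conservation of $\mathcal P$ bounds $|c_1+c_2-2c_0|$ by the same quantity, and (6.4) follows.

Next, if $f_t=\partial_x\mathcal Df+g$, Kato's identity reads
$$\frac d{dt}\int wf^2=\int\big[-5w_xf_{xx}^2+(5w_{xxx}-3w_x)f_x^2+(w_t+w_{xxx}-\partial_x^5w)f^2+2wfg\big].$$
Let $w$ be a positive combination of functions $\chi(x-y(t))$ with $\dot y\ge c_0/4$. Since $|\chi^{(k)}|\le C\gamma^{k-1}\chi'$ and $\gamma$ is small,
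$$\frac d{dt}\int wf^2\le-\kappa\int w_x(f_{xx}^2+f_x^2+f^2)+2\int wfg.\tag{6.5}$$
For $f=u$, the last term is $\frac43\int w_xu^3$. This gives the almost monotonicity
$$\frac d{dt}\int\chi(x-y)u^2\le C\sum_je^{-\gamma|y-x_j|}.\tag{6.6}$$
Taking $y(s)=x_2(s)+A+\frac{c_0}4(t-s)$, we obtain, for $t_0\le t$ and $A\ge0$,
$$\int\chi(x-x_2(t)-A)u(t)^2\le\int\chi\big(x-x_2(t_0)-A-\tfrac{c_0}4(t-t_0)\big)u(t_0)^2+Ce^{-\gamma A}.\tag{6.7}$$

### 6.2. Estimates for the radiation

**Lemma 6.2.** *There is $\sigma_0>0$ such that, for small $\eta$, a solution which lies in $\mathcal U(\eta)$ on $[t_0,t_1]$ satisfies*
$$\mathcal N(t_1)+\int_{t_0}^{t_1}r^2dt\le C\mathcal N(t_0)+C\int_{t_0}^{t_1}e^{-1.9\alpha_0\ell}dt,\tag{6.8}$$
$$\mathcal N(t_1)\le C\int\chi\big(x-x_1(t_0)-\sigma_0(t_1-t_0)\big)\varepsilon(t_0)^2+Ce^{-1.8\alpha_0\ell(t_1)}.\tag{6.9}$$

*Proof.* We choose a large $R$, then a small $\sigma_0$, and then $\eta$. In this proof, $o(1)$ denotes a quantity made small by these choices. Constants do not depend on $R$ unless indicated.

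*Step 1: the weight.* For $0\le\sigma\le\sigma_0$, set
$$y_1=x_1+2R+\sigma(t_1-t),\qquad y_2=\max(y_1,x_2+2R),\qquad w=\chi(x-y_1)+e^{4\gamma R}\chi(x-y_2).$$
Let $w_j=w(t,x_j)$ and $\mathcal K=\int w_x(\varepsilon_{xx}^2+\varepsilon_x^2+\varepsilon^2)$. The logarithmic $x$-derivatives of $w$ and $w_x$ are bounded by $\gamma$, and $\dot w_j\le C(\sigma+\eta)w_j$. Furthermore,
$$w\simeq w_x\simeq w_je^{\gamma(x-x_j)}\qquad\text{for }|x-x_j|\le2R.\tag{6.10}$$
For $j=1$ this holds because $x\le y_1\le y_2$. For $j=2$ we have $x\le y_2$, and the first term of $w$ is at most twice the second. In particular, $w_j\int e^{-\gamma|x-x_j|}\varepsilon^2\le C\mathcal K$.

*Step 2: the global estimate.* Apply (6.5) to (6.1). The cubic term is $o(1)\mathcal K$. The potential and modulation terms of pulse $j$ are at most $Cw_j\nu_j(\nu_j+\iota)$. The term containing $q_1q_2$ is at most $C(w_2\mathcal K)^{1/2}e^{2\gamma\ell}\iota$. Thus
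$$\frac d{dt}\int w\varepsilon^2\le-\kappa\mathcal K+C\sum_jw_j\nu_j^2+Cw_2e^{-1.9\alpha_0\ell}.\tag{6.11}$$

*Step 3: the local estimate.* Let $\theta$ be smooth, equal to $1$ on $[-1,1]$, and supported in $[-2,2]$. Put $f_j(t,x)=\theta(x/R)\varepsilon(t,x+x_j)$, and use Lemma 6.1 with $a=\gamma/2$. By (6.10), $w_j\|f_j\|_{X^2}^2\le C\mathcal K$. By (3.1), the pairings of $f_j$ with $q_{c_0}$ and $q_{c_0}'$ are $o(1)\nu_j$. The region $|x-x_j|>R$ contributes $o(1)\mathcal K$ to $w_j\nu_j^2$. Hence
$$w_j\nu_j^2\le Cw_j\Lambda(f_j)+o(1)\mathcal K.\tag{6.12}$$
Modulo $\operatorname{ran}\Pi$, we have $\partial_tf_j=\mathcal Af_j+g_j$ with
$$w_j\|g_j\|_{X^{-2}}^2\le o(1)\mathcal K+C_Rw_j\iota^2.$$
Indeed, $g_j$ consists of the following terms.

- The commutator with the cutoff has order four and coefficients $O(1/R)$.
- The terms containing $\dot x_j-c_0$, $q_{c_j}-q_{c_0}$, $\varepsilon^2$, or the potential of the other pulse have coefficients $o(1)$.
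- The modulation term of pulse $j$ lies within $o(1)(\nu_j+\iota)$ of $\operatorname{ran}\Pi$.
- The interaction term and the other modulation term are $O_R(\iota)$ on the support of the cutoff.

*Step 4: conclusion.* For a large constant $C_2$, independent of $R$, let $\mathcal F=\int w\varepsilon^2+C_2\sum w_j\Lambda(f_j)$. By (6.11), (6.12) and Lemma 6.1,
$$\dot{\mathcal F}+\kappa\mathcal K\le C_Rw_2e^{-1.9\alpha_0\ell}.$$
Now fix $R$. Then $\mathcal F\simeq\int w\varepsilon^2$ and $w\simeq\chi(x-x_1-\sigma(t_1-t))$. Taking $\sigma=0$ gives (6.8). For $\sigma=\sigma_0$, we have $w_2\le Ce^{\gamma\ell-\gamma\sigma_0(t_1-t)}$. Since $|\dot\ell|\le C\eta$, integration gives (6.9). ∎

### 6.3. Motion of the pulses

**Lemma 6.3 (Free flight).** *Let $\lambda>0$ be sufficiently small. Suppose that $u\in\mathcal U(\eta)$ and $\ell\ge L$ on $[t_0,t_1]$. Assume that $v_0=v(t_0)\ne0$ and*
$$\mathcal N(t_0)\le\lambda|v_0|,\qquad e^{-\alpha(c)L}\le\lambda v_0^2\quad\text{for }|c-c_1(t_0)|\le2|v_0|.$$
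*Then $\int_{t_0}^{t_1}(r^2+F+|\dot c_j|)\,dt\le C\lambda|v_0|$, and for $t_0\le s\le t\le t_1$,*
$$|\ell(t)-\ell(s)-v_0(t-s)|\le\tfrac12|v_0|(t-s)+1.\tag{6.13}$$

*Proof.* As long as $\int_{t_0}^t(r^2+F)\le\sqrt\lambda|v_0|$, the $c_j$ vary by at most $C\sqrt\lambda|v_0|$, by (6.3). By (6.2), $|\dot\ell-v|\le\frac14|v_0|+Cr^2/|v_0|$, so (6.13) holds. It follows that
$$\int F\,dt\le\lambda v_0^2\int e^{-\alpha_0(\ell-L)/2}dt\le C\lambda|v_0|.$$
Now (6.8) gives $\int r^2\le C\lambda|v_0|$, which closes the bootstrap. ∎

If $v_0>0$ and $\ell(t_0)\ge L+2$, then (6.13) keeps $\ell$ above $L$. Such a solution splits strictly, provided it remains in $\mathcal U(\eta)$.

Choose a continuous branch of $\arg\Gamma$ near $c_0$, and define
$$L_k(c)=\frac{\arg\Gamma(c)+2\pi k}{\beta(c)},\qquad h_k(c)=V_c(L_k(c)),\qquad H=\tfrac14M(c_1)v^2+V_{c_1}(\ell).$$
By Lemma 2.2, as $k\to\infty$ the function $e^{\alpha L_k}V_c(L_k+y)$ converges in $C^1[-1,\infty)$ to
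$$\hat V(y)=|\Gamma|e^{-\alpha y}\cos\beta y.$$
Note that $\hat V'(0)<0$ and $\hat V(y)<\hat V(0)$ for $y>0$. A particle with energy $h_k$ is therefore reflected at $L_k$, and it clears all the barriers further out.

**Lemma 6.4 (Escape).** *Let $k$ be large. Put $c_*=c_1(t_0)$, $L=L_k(c_*)$ and $\omega=e^{-\alpha(c_*)L/2}$. Suppose that at time $t_0$,*
$$H=h_k(c_*),\qquad\ell\ge L,\qquad\mathcal N\le\omega^{3/2}.$$
*Then $\ell\ge L-1$ and $|v|\le C\omega$ for $t\ge t_0$, as long as $u\in\mathcal U(\eta)$, with $C$ independent of $k$. If $u$ remains in $\mathcal U(\eta)$, it splits strictly.*

*Proof.* Evaluate $M$, $V$, $h_k$ and $\alpha$ at $c_*$, and call $\frac14Mv^2+V(\ell)$ the energy. Let $y=\ell-L$. Fix a large $Y$, and then let $k\to\infty$.

Consider a time at which $y\ge Y$, the energy lies in $[h_k/2,2h_k]$, $\mathcal N=O(\omega^{3/2})$ and $c_j-c_*=O(\omega)$. Then $|v|\simeq\omega$, and Lemma 6.3 applies with the lower bound $L+Y-2$ and $\lambda=Ce^{-\alpha Y}$. If $v>0$, we are done. If $v<0$, then $y$ reaches $Y$, and meanwhile the energy changes by $O(e^{-\alpha Y}\omega^2)$. Since $e^{-1.9\alpha_0\ell}\le\omega F$, estimate (6.8) preserves $\mathcal N=O(\omega^{3/2})$.

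We may therefore start with $0\le y\le Y$ and energy $h_k(1+O(e^{-\alpha Y}))$. Use the time variable $\tau=\omega t$. On a bounded $\tau$-interval, as long as $y\ge-1$ and $c_j-c_*=O(\omega)$, estimate (6.8) gives $\int r^2dt=O(\omega^{3/2})$. Hence $\int r\,dt=O(\omega^{1/4})$. Also,
$$2\int q_1q_2q_j'=(-1)^{j+1}V'(\ell)+O(\omega\iota).\tag{6.14}$$
By (6.2), (6.3) and Gronwall's inequality, the bound on $c_j-c_*$ persists, and $(y,v/\omega)$ stays within $o(1)$ of a solution $(y,y')$ to $My''=-2\hat V'(y)$. The energy of this solution is close to $\hat V(0)$. It therefore remains in $y>-\frac12$ and reaches $Y+1$ with positive velocity, in a time bounded in terms of $Y$. The case $v>0$ above then applies. ∎

### 6.4. Trapping

Given $\eta$, choose $k$ large and then $\delta$ small. For $u(0)\in\mathcal U(\delta)$, we initially have $\ell>L_k(c_1)$ and $H<h_k(c_1)$.

As long as $H<h_k(c_1)$, the distance cannot equal $L_k(c_1)$. Thus $\ell>L_k(c_1)$ and $|v|\le C\omega$, where $\omega=e^{-\alpha(c_1)L_k(c_1)/2}$. The right side of (6.4) is then at most $\omega^{3/2}$. If $H$ ever reaches $h_k(c_1)$, Lemma 6.4 applies from that time on.

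In both cases, (6.4) keeps $u$ in $\mathcal U(\eta/2)$ as long as it lies in $\mathcal U(\eta)$. By continuity and reflection, $u(t)\in\mathcal U(\eta)$ for all $t\in\mathbb R$. ∎

## 7. Proof of Theorem 4.3

A weakly continuous distributional solution $U:\mathbb R\to\mathcal U(\eta)$ will be called *nonradiating* if, for some $C_U$,
$$\int_{x<x_1(t)-A}U^2+\int_{x>x_2(t)+A}U^2\le C_Ue^{-\gamma A}\qquad(t\in\mathbb R,\ A\ge0).\tag{7.1}$$
The solution in Theorem 4.3 is nonradiating. This follows by letting $t_0\to-\infty$ in (6.7) and by reflection. We prove that, for small $\eta$, every nonradiating solution is a traveling wave. In this section, $o(1)$ refers to the limit $\eta\to0$.

### 7.1. Two-sided estimates

Take $a=\gamma/4$ and define
$$\|f\|_*=\|e^{a(x-x_2)}f\|_{L^2}+\|e^{-a(x-x_1)}f\|_{L^2}.$$
Then $\sup_t\|U\|_*<\infty$, and
$$\|f\|_{L^2}+\int(1+|x-x_1|)|f|\le Ce^{a\ell}\|f\|_*.\tag{7.2}$$

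The solution $U$ is smooth. Indeed, by (5.6), $e^{t\partial_x(\mathcal D+c_0)}$ maps $X^{s-1}$ to $X^{s+2}$ with norm $O(t^{-3/4})$. On a time interval, Duhamel's formula thus improves bounds in $X^s$ and $H^{\max(s,1)}$ to a bound in $X^{s+2}$. By reflection the same holds for the opposite weight, and the two bounds together control $H^{s+2}$. By induction, every derivative of $U$ has finite $*$-norm, bounded in terms of $C_U$ and $\ell(t)$. In particular, (2.1) holds. We call a function *regular* if all its derivatives have $*$-norms which are locally bounded in time.

**Lemma 7.1.** *Let $\rho$ be regular and orthogonal to $q_j$ and $q_j'$, with $\sup_t\|\rho\|_*<\infty$. Suppose that*
$$\rho_t=\partial_x\big(\mathcal D\rho-2(q_1+q_2)\rho-p\rho\big)+\sum_j(A_jq_j'+B_j\psi_j)+g_0+\partial_xg_1,$$
*where $|p|\le C\eta$. Then*
$$\sup_t\Big(\|\rho\|_*+\sum_j(|A_j|+|B_j|)\Big)\le C\sup_t(\|g_0\|_*+\|g_1\|_*).$$

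*Proof.* Let $g$ be the supremum on the right. Differentiating the orthogonality conditions gives $|A_j|+|B_j|\le C(\|\rho\|_*+g)$.

Apply Lemma 6.1 to $\rho(t,\cdot+x_2)$. The left pulse has only a small effect in this weight. We have
$$\|e^{a(x-x_2)}q_1\rho\|_{L^2}\le Ce^{-a\ell}\|e^{-a(x-x_1)}\rho\|_{L^2},$$
and the terms with $A_1$ and $B_1$ carry the same factor $e^{-a\ell}$. The terms with $p$, $\dot x_2-c_0$ and $q_{c_2}-q_{c_0}$ carry a factor $O(\eta)$. So do those with $A_2$ and $B_2$, modulo $\operatorname{ran}\Pi$. The source therefore has $X^{-2}$ norm at most $o(1)\|\rho\|_*+Cg$.

Integrating from $t=-\infty$ and using orthogonality, we find
$$\sup_t\|e^{a(x-x_2)}\rho\|_{L^2}\le o(1)\sup_t\|\rho\|_*+Cg.$$
The reflected argument, integrated from $t=+\infty$, bounds the other half of the norm. Adding the two estimates proves the lemma. ∎

Since $\|q_1q_2\|_*\le CF$, applying the lemma to (6.1) gives
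$$\sup_t\big(\|\varepsilon\|_*+|\dot x_j-c_j|+|\dot c_j|\big)\le CF_0,\qquad F_0=\sup_tF.\tag{7.3}$$

### 7.2. The distance is almost constant

Define $c_*$ near $c_0$ by $\mathcal P(U)=2P(c_*)$, and put
$$\ell_0=\inf_t\ell,\qquad\omega=e^{-\alpha(c_*)\ell_0/2}.$$
For the rest of this section, $M,I,I',V,G,W$ refer to the speed $c_*$ unless another speed is shown.

**Lemma 7.2.** *We have $F_0\le C\omega^2$, and for all $t$,*
$$|c_j-c_*|\le C\omega,\qquad\ell-\ell_0=o(1),\qquad|V''(\ell)|\simeq\omega^2,\qquad|W'(\ell)|\simeq\ell_0\omega^2.$$

*Proof.* By (7.3), $\ell_0\le\ell(t+s)\le\ell(t)+v(t)s+CF_0(1+s^2)$ for all $s$. Optimizing in $s$ gives
$$v^2\le CF_0(\ell-\ell_0+1).\tag{7.4}$$
We also have
$$2P(c_*)=P(c_1)+P(c_2)+\int q_1q_2+\tfrac12\|\varepsilon\|_{L^2}^2.\tag{7.5}$$
At times with $\ell\le2\ell_0$, these relations and the rough bound $F_0\le e^{-0.99\alpha_0\ell_0}$ give $\ell|c_j-c_*|\le1$. Hence $F\le C\omega^2$ at these times. At all other times this bound is immediate. Thus $F_0\le C\omega^2$.

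Now consider times with $\ell\le\ell_0+2$. By (7.4), (7.5), (6.3) and (6.14), we have $c_j-c_*=O(\omega)$ and
$$M(c_1+c_2-2c_*)=-G(\ell)+O(\omega^2),\qquad M\dot c_2=-V'(\ell)+O(\omega^{5/2}).\tag{7.6}$$
Consequently,
$$\int\varepsilon=\int U-I(c_1)-I(c_2)=\int U-2I+\frac{I'}MG(\ell)+O(\omega^2).\tag{7.7}$$

Let $J=\int(x-x_1)\varepsilon$. By (7.2), both $J$ and $\int\varepsilon$ are $O(\omega^{7/4})$. Differentiate the identity $\int(x-x_1)U=\ell I(c_2)+J$ using (2.1). By (7.3), (7.5) and $cI(c)=2P(c)$,
$$\dot J+\ell I'(c_2)\dot c_2=2\mathcal P(U)-\sum_j\dot x_jI(c_j)-\dot x_1\int\varepsilon=2G(\ell)-c_*\int\varepsilon+O(\omega^2).$$
Insert (7.6) and (7.7), and use $2M-c_*I'=I$. Since $\int U$ is conserved, the result is
$$W(\ell)=\text{const}+M\dot J+O(\omega^2).$$

Average this over a time interval of length $\omega^{-1/2}$, during which $\ell$ changes by $O(\omega^{1/2})$. We find that $W(\ell(t))=\text{const}+O(\omega^2)$ whenever $\ell(t)\le\ell_0+1$, with the same constant at all such times. By (2.4), the function
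$$y\mapsto\operatorname{Re}\big(\Theta\Gamma e^{-i\beta\ell_0}e^{-\mu y}\big)$$
varies by $O(1/\ell_0)$ on the interval of values which $\ell-\ell_0$ takes in $[0,1]$. Since $\Theta\Gamma\ne0$, its oscillation on an interval of length $d\le1$ is at least $\kappa d^2$. Hence $\ell-\ell_0=O(\ell_0^{-1/2})$ for all $t$.

Now (7.6) holds for all $t$, and $V'(\ell)$ varies by $o(\omega^2)$. As $c_2$ is bounded, $V'(\ell)=o(\omega^2)$. Thus $\mu\Gamma e^{-\mu\ell}=i\varsigma+o(\omega^2)$ for a real number $\varsigma$ with $|\varsigma|\simeq\omega^2$. It follows that
$$V''(\ell)=-\beta\varsigma+o(\omega^2),\qquad W'(\ell)=\ell_0\varsigma\operatorname{Im}\Theta+o(\ell_0\omega^2).\tag{7.8}$$
Hypothesis 3.1(ii) completes the proof. ∎

### 7.3. The linearized equation

To pass from almost constant to constant, we repeat the argument for the operator
$$\mathcal Tz=z_t-\partial_x(\mathcal Dz-2Uz).$$

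**Lemma 7.3.** *Let $z$ be real and regular, with $\sup_t\|z\|_*<\infty$. If $\langle z,U\rangle=0$ and $\mathcal Tz\in\mathbb RU_x$ for all $t$, then $z\in\mathbb RU_x$ for all $t$.*

*Proof.* The hypotheses are preserved if we subtract a bounded, time-dependent multiple of $U_x$. The matrix of pairings of $U_x,q_2',\psi_1,\psi_2$ with $q_1',q_2',q_1,q_2$ is uniformly invertible. We may therefore assume that
$$z=-d\,q_2'+e_1\psi_1+e_2\psi_2+\rho,\qquad\rho\perp q_j,q_j',\qquad\mathcal Tz=s(t)U_x.$$
We must show that $z=0$. Differentiating the orthogonality conditions shows that $s$ is bounded. Let $d^*=\sup|d|$ and $e^*=\sup(|e_1|+|e_2|)$.

*Step 1: sizes.* We compute
$$\mathcal Tq_2'=-(\dot x_2-c_2)q_2''+\dot c_2\psi_2'+2\partial_x\big((U-q_2)q_2'\big),$$
$$\mathcal T\psi_j-q_j'=-(\dot x_j-c_j)\psi_j'+\dot c_j\partial_c\psi_j+2\partial_x\big((U-q_j)\psi_j\big).$$
As sources in Lemma 7.1, these have sizes $O(\omega^2)$ and $O(\omega^{7/4})$, respectively. The equation for $\rho$ is
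$$\mathcal T\rho=(s-e_1)q_1'+(s+\dot d-e_2)q_2'-\sum_j\dot e_j\psi_j+s\varepsilon_x+d\,\mathcal Tq_2'-\sum_je_j(\mathcal T\psi_j-q_j').\tag{7.9}$$
Lemma 7.1 gives, after absorbing the term $C\omega^2\sup|s|$,
$$\|\rho\|_*+|s-e_1|+|\dot d-e_2+e_1|+|\dot e_j|\le C(\omega^2d^*+\omega^{7/4}e^*).\tag{7.10}$$
The constraint $\langle z,U\rangle=0$ reads
$$M(e_1+e_2)=-G'(\ell)d+O(\omega^{5/2}d^*+\omega e^*).\tag{7.11}$$
Integrating $\dot d$ over a time $1/\omega$ and using (7.10), we find $|e_2-e_1|\le C(\omega d^*+\omega^{3/4}e^*)$. Together with (7.11), this gives $e^*\le C\omega d^*$.

If $d^*=0$, then $z=0$. Otherwise, normalize $d^*=1$. Then $e_j$, $s$ and $\dot d$ are $O(\omega)$, and the right side of (7.10) is $O(\omega^2)$.

*Step 2: the force.* Pair (7.9) with $q_1$. By orthogonality,
$$\langle\mathcal T\rho,q_1\rangle=-\dot c_1\langle\rho,\psi_1\rangle-2\langle\rho,(U-q_1)q_1'\rangle=O(\omega^3).$$
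Moreover, $\langle\mathcal Tq_2',q_1\rangle=\int q_1^2q_2''+O(\omega^3)$. Therefore
$$M\dot e_1=V''(\ell)d+O(\omega^{5/2}).\tag{7.12}$$

*Step 3: the first moment.* The integral $\int z$ is conserved, and it is $O(\omega^{7/4})$ by (7.2) and (7.11). Since $\langle z,U\rangle=0$,
$$\frac d{dt}\int(x-x_1)z=-\dot x_1\int z-s\int U=-c_*\int z-2Ie_1+O(\omega^2).$$
On the other hand,
$$\int(x-x_1)z=dI(c_2)-e_1I'\ell+\tilde J,\qquad\tilde J=\ell\big(e_1I'+e_2I'(c_2)\big)+\int(x-x_1)\rho=O(\omega^{7/4}).$$
Comparing the two expressions gives
$$I(e_1+e_2)-I'\ell\dot e_1+\dot{\tilde J}=\text{const}+O(\omega^2).$$
By (7.11) and (7.12), this becomes
$$W'(\ell)d=\text{const}+M\dot{\tilde J}+O(\omega^2).$$
Average over intervals of length $\omega^{-1/2}$ and use (7.8). We find that $d$ is within $o(1)$ of a constant, which must be $\pm1$ by the normalization. By (7.12), $\dot e_1$ then has a fixed sign and modulus at least $\kappa\omega^2$. This contradicts the boundedness of $e_1$. ∎

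Since $\ell$ is bounded, Lemma 7.3 applies to $z=U_t$. It gives $U_t=-c(t)U_x$, so $U$ is a moving copy of one profile $Q$. The equation $\mathcal DQ+c(t)Q-Q^2=0$ forces $c(t)$ to be constant. This proves Theorem 4.3. ∎

## 8. Proof of Theorems 4.1 and 4.4

Let $u(0)\in\mathcal U(\delta)$, so that $u(t)\in\mathcal U(\eta)$ for all $t$. Define
$$m_+=\limsup_{t\to\infty}\int\chi(x-c_0t/2)u(t)^2.$$
Applying (6.6) with $y(t)=x_1(t_0)-A+\frac{c_0}4(t-t_0)$ gives
$$m_+\le\int\chi(x-x_1(t_0)+A)u(t_0)^2+Ce^{-\gamma A}\qquad(t_0\in\mathbb R,\ A\ge0).\tag{8.1}$$

### 8.1. Splitting

Suppose that $\ell\to\infty$. Then $\mathcal N\to0$ by (6.9). Letting $t_0\to\infty$ and then $A\to\infty$ in (8.1), we obtain $m_+\le2\liminf\sum P(c_j)$. But
$$\int\chi(x-c_0t/2)u^2=2\sum_jP(c_j)+\int\chi(x-c_0t/2)\varepsilon^2+o(1).$$
Hence $\sum P(c_j)$ converges, and $\varepsilon\to0$ in $L^2(x>c_0t/2)$. Interpolation with the $H^2$ bound gives convergence in $H^1$.

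If $v\to0$, the $c_j$ converge to a common limit, because $P$ is strictly increasing. Otherwise, Lemma 6.3 applies on $[t_0,\infty)$ for some late time $t_0$. The $c_j$ then converge to distinct limits, and $c_1^+<c_2^+$ because $\ell\to\infty$. Together with (6.2), this proves alternative (a).

For Theorem 4.4, delete the second pulse from the preceding arguments. Estimate (6.4), without $v$ and $\iota$, gives orbital stability. Lemma 6.2 gives $\mathcal N\to0$ and $\int r^2dt<\infty$, so $c_1$ converges by (6.3). The first paragraph above gives convergence on the half-line. ∎

### 8.2. Capture

Suppose that $t_k\to\infty$ and that $\ell(t_k)$ is bounded. Along a subsequence, $u(t_k+t,\cdot+x_1(t_k))$ converges to a solution $U:\mathbb R\to\mathcal U(2\eta)$. The convergence is weak in $H^2$ and strong in $H^1_{\rm loc}$, locally uniformly in $t$. The parameters converge as well.

By (6.7), $\limsup_{t\to\infty}\int\chi(x-x_2-A)u^2\le Ce^{-\gamma A}$. Thus $U$ satisfies the right half of (7.1), and no $L^2$ mass escapes to the right in the limit. We can therefore pass to the limit in (8.1) with $t_0=t_k+t$. Writing $x_1^U$ for the position parameter of $U$, and using Fatou's lemma for the first inequality, we get
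$$\int U(t)^2\le m_+\le\int\chi(x-x_1^U(t)+A)U(t)^2+Ce^{-\gamma A}.$$
This gives the left half of (7.1), and also $\int U^2=m_+$. By Section 7, $U(0)=Q$ is a double pulse. Weak convergence and equality of the norms show that
$$\|u(t_k)-Q(\cdot-x_1(t_k))\|_{L^2(x>c_0t_k/2)}\to0.\tag{8.2}$$
It remains to remove the subsequence.

**Lemma 8.1.** *The double pulses with $x_1=0$ and a given value of $\mathcal P$ are isolated in $L^2$.*

*Proof.* Suppose that $Q_k\to Q$ and $Q_k\ne Q$. After small translations, $Q_k-Q\perp Q'$ and still $Q_k\ne Q$. Let $c$ be the speed of $Q$. The differences $z_k=(Q_k-Q)/\|Q_k-Q\|_{L^2}$ solve
$$(\mathcal D+c)z_k=(Q_k+Q)z_k-\lambda_kQ_k.$$
Pairing with $Q$ shows that the numbers $\lambda_k$ are bounded. Hence $z_k$ is bounded in $H^4$, and the right side is precompact in $L^2$. A subsequence converges to a function $z\ne0$ with $z\perp Q,Q'$ and $(\mathcal D+c-2Q)z\in\mathbb RQ$. This function decays exponentially at any rate less than $\alpha(c)$, so $z(x-ct)$ contradicts Lemma 7.3. ∎

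The function $\Delta(t)=\|u(t)-Q(\cdot-x_1(t))\|_{L^2(x>c_0t/2)}$ is continuous and has lower limit zero. If it does not tend to zero, it takes each small value $d>0$ along some sequence of times tending to infinity. The distance $\ell$ is bounded along this sequence. By (8.2), there is then a double pulse at distance $d$ from $Q$, with $x_1=0$ and the same momentum. This contradicts Lemma 8.1.

Thus $\Delta\to0$, and interpolation gives convergence in $H^1$. The modulation equations express $\dot x_1$ as a function of $u$ which is continuous under local convergence, so $\dot x_1\to c^+$. This proves (b) and completes the proof of Theorem 4.1. ∎

## 9. Proof of Theorem 4.2

### 9.1. Data which are localized on the right

Strict splitting is an open condition. Indeed, for such a solution $\mathcal N\to0$, $\ell\to\infty$, and $v$ has a positive limit. At a late time, the hypotheses of Lemma 6.3 hold strictly with $L=\ell-2$, and they persist for nearby data.

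To prove density, we use the Banach space $\mathcal Y=\{u\in H^2:e^{\gamma x/2}u\in L^2\}$, which is dense in $H^2$. We claim that a solution with data in $\mathcal Y\cap\mathcal U(\delta)$ which splits must split strictly.

By (6.9) and $|\dot\ell|\le C\eta$, such a solution satisfies $\mathcal N\le C_ue^{-1.8\alpha_0\ell}$. Suppose that $\ell\to\infty$ and $v\to0$, so that $H\to0$. For each large $k$ there is a time with $\ell=L_k(c_1)$, and at that time $H\ge h_k(c_1)$. Let $t_k$ be the last time at which $H=h_k(c_1)$. Afterwards $\ell\ne L_k(c_1)$, so $\ell\ge L_k(c_1)$ at time $t_k$. For large $k$, Lemma 6.4 applies at $t_k$ and contradicts $v\to0$. This proves the claim.

By Theorem 4.1 and Baire's theorem, it now suffices to show that the captured data form a meager subset of $\mathcal Y$.

### 9.2. An expanding cone

Let $Q$ be a double pulse of speed $c$ with $x_1=0$, and let $\mathcal L_Q=\mathcal D+c-2Q$.

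**Lemma 9.1.** *The operator $\partial_x\mathcal L_Q$ has an $L^2$ eigenvalue with positive real part.*

*Proof.* The operator $\mathcal L_Q$ is uniformly positive outside a finite-dimensional subspace of $H^2$. The index theorem of Lin and Zeng [13, Theorem 2.3] therefore gives
$$k_r+2k_c+2k_i^{\le0}+k_0^{\le0}=n^-(\mathcal L_Q).$$
Here $n^-$ is the Morse index, and $k_r+2k_c$ counts the eigenvalues of $\partial_x\mathcal L_Q$ with positive real part. The number $k_i^{\le0}$ counts the nonpositive directions of $\mathcal L_Q$ on the generalized eigenspaces for eigenvalues in $i(0,\infty)$. The number $k_0^{\le0}$ counts them on the generalized kernel $E_0$ modulo $\ker\mathcal L_Q$.

An eigenfunction $f$ with eigenvalue $i\tau\ne0$ is orthogonal to $Q$, and it is exponentially localized by Section 5.2. Lemma 7.3, applied to the real and imaginary parts of $e^{i\tau t}f(x-ct)$, excludes it. Thus $k_i^{\le0}=0$.

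The range of $\partial_x\mathcal L_Q$ lies in $Q^\perp$. Lemma 7.3 and induction along Jordan chains give $E_0\cap Q^\perp=\mathbb RQ'$. Hence $\dim E_0\le2$ and $k_0^{\le0}\le1$.

Finally, $\langle\mathcal L_Qq_i,q_j\rangle=-\delta_{ij}\int q_{c_0}^3+O(\eta)$, so $n^-(\mathcal L_Q)\ge2$. It follows that $k_r+2k_c\ge1$. ∎

A captured solution approaches $Q$ only on a half-line. The radiation behind it need not be small compared with this eigenvalue. We therefore work in the space $Z=L^2(\chi\,dx)$.

**Lemma 9.2.** *There are a nonempty open cone $\mathcal C\subset Z$ and numbers $d_1,d_Q>0$ with the following property. Let $u$ and $\tilde u$ be solutions in $\mathcal U(\eta)$ such that*
$$\|u(t,\cdot+x_1(t))-Q\|_Z\le d_Q,\qquad\|\tilde u(t,\cdot+\tilde x_1(t))-Q\|_Z\le d_Q\qquad(t\ge0).$$
*Put $f(t)=(\tilde u-u)(t,\cdot+x_1(t))$. If $\|f(0)\|_Z\le d_1$, then $f(0)\notin\mathcal C$.*

*Proof.* The difference solves an equation of the form
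$$f_t=\partial_x\big(\mathcal Df+\sigma(t)f-(2Q+p)f\big).\tag{9.1}$$
We first consider all such equations with $\|p\|_{H^2}\le C\eta$ and $\|p\|_Z+|\sigma-c|\le d$. Let $\tilde S(t)$ be the evolution operator, and let $S(t)$ be the one for $p=0$, $\sigma=c$.

*Step 1: an energy estimate.* In (6.5), the function $p$ contributes $\int(\chi'p-\chi p_x)f^2$. On $x<0$ we have $\chi\le C\chi'$, so this term is absorbed for small $\eta$. On $x>0$, interpolation shows that $p\to0$ in $W^{1,\infty}$ as $d\to0$. Hence
$$\frac d{dt}\|f\|_Z^2+\kappa\int\chi'(f_{xx}^2+f_x^2+f^2)\le o(1)\|f\|_Z^2+C_Q\int e^{-\alpha_0|x|/2}f^2,\tag{9.2}$$
where $o(1)\to0$ as $d\to0$. This estimate also gives well-posedness of (9.1) in $Z$.

*Step 2: comparison of the evolutions.* Fix $T$, let $d_k\to0$, and let the data $f_k$ tend weakly to zero in $Z$. By (9.2), the Aubin–Lions lemma and uniqueness for the limiting equation, the solutions tend to zero in $L^2_{\rm loc}([0,T]\times\mathbb R)$. Using (9.2) again,
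$$\limsup\|\tilde S_k(T)f_k\|_Z\le\limsup\|f_k\|_Z.\tag{9.3}$$
The same holds for $S(T)$, which therefore has essential norm at most $1$.

Furthermore, $\tilde S_k(T)\to S(T)$ strongly, by Duhamel's formula for smooth data and by density. Decompose a weakly convergent sequence of unit vectors into its limit and a weakly null part, and apply (9.3) to both evolutions. This shows that
$$\|\tilde S(T)-S(T)\|\le3\qquad\text{for sufficiently small }d.\tag{9.4}$$

*Step 3: the cone.* By Lemma 9.1, the spectral radius of $S(1)$ exceeds $1$, and hence exceeds its essential spectral radius. Let $\Pi_u$ be the finite-rank spectral projection for the eigenvalues of largest modulus. Note that $\Pi_uQ'=0$. Define
$$\mathcal C=\{f:\|(1-\Pi_u)f\|_Z<\|\Pi_uf\|_Z\}.$$
There are $1<\varrho_1<\varrho_2$ such that, for integers $T$, the operator $S(T)$ expands $\operatorname{ran}\Pi_u$ by at least $\kappa\varrho_2^T$ and has norm at most $C\varrho_1^T$ on $\ker\Pi_u$. Fix a large $T$. Then every operator satisfying (9.4) maps $\mathcal C$ into itself and at least doubles $\|\Pi_uf\|_Z$ there.

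*Step 4: contradiction.* Choose $d_1$ small and $d_Q=d_1^2$. Suppose that $f(0)\in\mathcal C$ and $\|f(0)\|_Z\le d_1$. Both $\dot x_1$ and $\dot{\tilde x}_1$ are close to $c$. Whenever $\|f(nT)\|_Z\le d_1$, the shift $y=\tilde x_1-x_1$ is small at time $nT$, and hence on $[nT,(n+1)T]$. Thus (9.4) applies on this interval.

It follows that there is a first $n$ with $\|f(nT)\|_Z>d_1$. At that time, $f\in\mathcal C$ and $\|f\|_Z\le Cd_1$. But $f=Q(\cdot-y)-Q+O(d_Q)$ in $Z$. Hence $|y|\le Cd_1$ and $f=-yQ'+O(d_1^2)$. This gives $\|\Pi_uf\|_Z\le Cd_1^2$, whereas $f\in\mathcal C$ requires $\|\Pi_uf\|_Z>d_1/2$. For small $d_1$ this is impossible. ∎

### 9.3. Captured data are meager

Since $Z$ is separable, the double pulses with $x_1=0$ are covered by countably many open $Z$-balls with centers $Q_i$ and radii $d_{Q_i}/2$. By Theorem 4.1(b), every captured datum belongs to one of the relatively closed sets
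$$\mathcal B_{i,n}=\big\{u_0\in\mathcal U(\delta):\|u(t,\cdot+x_1(t))-Q_i\|_Z\le d_{Q_i}\text{ for all }t\ge n\big\}.$$

Let $u_0\in\mathcal B_{i,n}$. The derivative $D\Phi_n(u_0)$ is an automorphism of $H^2$, and $H^2$ is dense in $Z$. There is therefore $h\in C_c^\infty$ such that $(D\Phi_n(u_0)h)(\cdot+x_1(n))$ lies in the open cone of $Q_i$. For small $s>0$, the same is true of $\Phi_n(u_0+sh)-\Phi_n(u_0)$. By Lemma 9.2, $u_0+sh\notin\mathcal B_{i,n}$.

Each $\mathcal B_{i,n}\cap\mathcal Y$ is thus nowhere dense in $\mathcal Y$. By Section 9.1, this proves Theorem 4.2. ∎

## 10. Conclusions

Newton's law (1.2) describes the motion of two pulses on its natural time scale, but it does not predict their final state. Its periodic orbits are incompatible with the conservation of $\int u$ for a localized solution. The double pulses are the only bound states which survive, and the data they attract form a nowhere dense set.

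Several questions remain. The proof of Theorem 3.2 does not locate the finitely many exceptional speeds, and we make no claim about the dynamics there. We have not estimated the lifetime of an oscillating pair, which would be needed for a quantitative comparison with the simulations in [6, 8, 20]. Finally, for three or more pulses the analogue of (2.4) gives only one relation between several distances. A rigidity theorem in that case would require a further idea.
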